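\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\Snear}{\Sigma_{\mathrm{near}}}
\newcommand{\Spar}{\Sigma_{\mathrm{par}}}
\newcommand{\Sfar}{\Sigma_{\mathrm{far}}}

\begin{document}

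\title{Dini kernels, testing and compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B20, 42C40, 47B07}
\keywords{$T(1)$ theorem, Dini condition, nonhomogeneous measure, compactness, weakly localized operator}

\begin{abstract}
We prove that the $T(1)$ theorem holds for singular integrals whose kernel has modulus of continuity $\omega$ if and only if $\omega$ satisfies the Dini condition $\int_0^1\omega(t)\,dt/t<\infty$. Earlier versions of the theorem need an extra factor $\log^{1/2}(1/t)$ in this integral. The proof works for every measure of polynomial growth, doubling or not. It also shows that such an operator is compact precisely when it and its transpose send weakly null sequences of normalized indicators of cubes to norm null sequences. On the line, boundedness and compactness can both be tested on the continuous Haar frame, although the operators need not be weakly localized with respect to that frame.
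\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

The purpose of this paper is to find exactly how smooth the kernel of a singular integral must be for boundedness and compactness to be decided by testing on simple functions. Batayneh and Mitkovski~\cite{BM} proved testing theorems for all operators that are weakly localized with respect to a continuous frame, and they proposed to treat Calder\'on--Zygmund operators in this way. The basic testing theorem for those operators is the $T(1)$ theorem of David and Journ\'e~\cite{DJ}. Its known proofs require more smoothness than the rest of Calder\'on--Zygmund theory, which works under the Dini condition. We show that the Dini condition is sufficient and that it cannot be weakened. The range of kernels covered in this way goes beyond what weak localization can reach.

A small example shows where the gain comes from. Suppose that a function $u$ on $[0,1)$ oscillates by at most $\epsilon$ on each dyadic interval of length $2^{-k}$. Each of its martingale differences of order $j\ge k$ has $L^2$ norm at most $\epsilon$, so the sum of those with $k\le j<2k$ has norm at most $\epsilon\sqrt k$. This is wasteful, since Bessel's inequality gives the bound $\epsilon$. A proof of the $T(1)$ theorem that estimates the Haar coefficients of the kernel one at a time loses this factor $\sqrt k$. We will keep the generations $k\le j<2k$ together.

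\subsection{Measures and kernels}
We use the norm $|x|=\max_i|x_i|$ on $\R^d$. A \emph{cube} is a set $Q=x+[0,\ell)^d$. Its side length is $\ell(Q)$, its center is $x_Q$, and $3Q$ is the concentric cube of side $3\ell(Q)$. We fix $0<n\le d$ and a nonzero Borel measure $\mu$ on $\R^d$ such that
\begin{itemize}
\item[(M)] $\mu(Q)\le \ell(Q)^n$ for every cube $Q$.
\end{itemize}
Lebesgue measure satisfies (M) with $n=d$. No doubling condition is imposed. We write $\norm{\cdot}$ for the norm of $L^2(\mu)$ and for the operator norm, $\norm{\cdot}_{ess}$ for the essential norm, and $\ip fg=\int fg\,d\mu$ for the bilinear pairing. In Sections 1--4, the constants implied by $\lesssim$ depend only on $d$ and $n$.

\begin{definition}
A \emph{modulus} is a nondecreasing subadditive function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0+)=0$. It is a \emph{Dini modulus} if $\int_0^1\omega(t)\,dt/t<\infty$. A function $K(x,y)$, defined for $x\ne y$, is an \emph{$\omega$-kernel} if
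\begin{itemize}
\item[(K1)] $\sup_{x\neq y}|x-y|^n|K(x,y)|<\infty$,
\item[(K2)] whenever $|x-x'|\le|x-y|/2$,
$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\omega\Big(\frac{|x-x'|}{|x-y|}\Big)\frac1{|x-y|^n}.$$
\end{itemize}
\end{definition}

For a Dini modulus and an integer $r\ge1$ put
$$\delta(r)=\int_0^{2^{-r}}\omega(t)\,\frac{dt}t .$$
Then $\delta(r)\to0$ as $r\to\infty$. Since $\omega$ is nondecreasing,
\begin{equation}\label{cond}
\sum_{k\in\{2r,4r,8r,\dots\}}k\,\omega(2^{-k})\le2\sum_{k>r}\omega(2^{-k})\lesssim\delta(r).
\end{equation}
Splitting into dyadic annuli and using (M), we also get, for all $x\in\R^d$ and $\rho>0$,
\begin{equation}\label{tail}
\int_{|y-x|\ge2^{r+1}\rho}\omega\Big(\frac{\rho}{|y-x|}\Big)\frac{d\mu(y)}{|y-x|^n}\lesssim\delta(r).
\end{equation}

\subsection{Singular integrals and testing constants}
Let $\Ss\subset L^2(\mu)$ be the linear span of the indicators of cubes.

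\begin{definition}\label{sio}
A linear map $T:\Ss\to L^2(\mu)$ is an \emph{$\omega$-singular integral} if there are a linear map $T^t:\Ss\to L^2(\mu)$ and an $\omega$-kernel $K$ such that $\ip{Tf}g=\ip f{T^tg}$ for $f,g\in\Ss$ and, for every cube $Q$,
$$T1_Q(x)=\int_QK(x,y)\,d\mu(y),\qquad T^t1_Q(x)=\int_QK(y,x)\,d\mu(y)$$
for $\mu$-almost every $x$ outside the closure of $Q$.
\end{definition}

We do not assume that $T$ is bounded. If $\omega$ is a Dini modulus and $h\in\Ss$ has mean zero, then $T^th\in L^1(\mu)$ by (K2) and \eqref{tail}. We write $T1=0$ if $\int T^th\,d\mu=0$ for all such $h$.

Our test functions are the unit vectors $\chi_Q=\mu(Q)^{-1/2}1_Q$. Put
$$v(Q)=\norm{T\chi_Q}+\norm{T^t\chi_Q},$$
with $v(Q)=0$ if $\mu(Q)=0$. The \emph{testing constant} and the \emph{essential testing constant} of $T$ are
$$V(T)=\sup_Qv(Q),\qquad V_{ess}(T)=\sup\Big\{\limsup_{i\to\infty}v(Q_i):\ \chi_{Q_i}\to0\text{ weakly}\Big\}.$$
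For a bounded $T$ we clearly have $V(T)\le2\norm T$ and $V_{ess}(T)\le2\norm T_{ess}$. Our main results, Theorems~\ref{main} and~\ref{compact}, are the converse estimates
$$\norm T\lesssim4^{rd}\,V(T)+\delta(r),\qquad\norm T_{ess}\lesssim4^{rd}\,V_{ess}(T)+\delta(r).$$
They hold for every Dini modulus and every $r\ge1$, the second one for bounded $T$. Theorem~\ref{sharp} shows that if $\omega$ is not a Dini modulus, then $V(T)<\infty$ does not imply boundedness.

\subsection{Kernel regularity in the $T(1)$ theorem}
David and Journ\'e~\cite{DJ} treated Lebesgue measure and $\omega(t)=Ct^\gamma$. Nazarov, Treil and Volberg~\cite{NTV1,NTV2} extended the theorem to measures satisfying (M). Weaker regularity has been measured by the conditions
\begin{equation}\label{logdini}
\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^\alpha\frac{dt}t<\infty .
\end{equation}
Meyer~\cite{Me} and Figiel~\cite{Fi} worked with $\alpha=1$. Deng, Yan and Yang~\cite{DYY} reached $\alpha=1/2$. (In \cite{Me,DYY} the modulus is measured in an integral sense; here we consider only pointwise moduli.) Grau de la Herr\'an and Hyt\"onen~\cite{GH} obtained $\alpha=1/2$ for measures satisfying (M), and theirs is the result closest to ours. Conditions with a logarithmic factor also appear in the later accounts \cite{AMV} and \cite[Chapter 12]{HNVW}. In contrast, once an operator is known to be bounded on $L^2$, the plain Dini condition gives the weighted theory, including the $A_2$ bound~\cite{La}.

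To our knowledge, it was open whether the $T(1)$ theorem holds for any $\alpha<1/2$, even for Lebesgue measure on the line. For a modulus comparable to $(\log1/t)^{-\beta}$ near $0$, the earlier results require $\beta>3/2$. We prove that the theorem is true for $\beta>1$ and false for $\beta\le1$.

A $T(1)$ theorem for compactness was first proved by Villarroya~\cite{V1}, who later considered nonhomogeneous measures~\cite{V2}. Those results assume additional decay of the kernel. Mitkovski and Stockdale~\cite{MS} removed that assumption for H\"older kernels and Lebesgue measure by a localization argument. Theorem~\ref{compact} needs no additional decay, and it applies to all Dini kernels and all measures satisfying (M).

Several parts of our proof are borrowed. We expand the operator as in \cite{BCR,Fi}. We use the random grids of \cite{NTV1,NTV2}, with a notion of good cube that involves a single ancestor, as in \cite{GH}. Grouping scales into blocks of doubling length is a device from the theory of rough convolution operators; see \cite{Wa,HRT}. The new step is Proposition~\ref{far}. There the terms are regrouped by the distance between the two variables of the kernel, and Carleson's embedding is applied to the kernel itself.

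\subsection{Weakly localized operators}\label{wl}
Let $\psi=1_{[0,1/2)}-1_{[1/2,1)}$ and $\psi_{a,b}(x)=a^{-1/2}\psi((x-b)/a)$. These functions form the continuous Haar frame of $L^2(\R)$. It is indexed by the affine group $\{(a,b):a>0,\ b\in\R\}$ with the measure $d\lambda=a^{-2}da\,db$. In~\cite{BM}, an operator $T$ is called $p$-weakly localized if the kernel $|\ip{T\psi_{a,b}}{\psi_{a',b'}}|$ satisfies Schur's test with the weight $p$, and its tails are uniformly small in the same sense. It is proved there that the norm and the compactness of such operators are controlled by their action on the frame. It is also conjectured that, for a suitable $p$, they are the weakly bounded Calder\'on--Zygmund operators with $T1=T^t1=0$.

We will see that for Dini kernels the testing criteria remain true, even without the conditions $T1=T^t1=0$ (Corollary~\ref{haar}). Weak localization itself can fail for every weight $p$ once $\beta<3/2$ (Proposition~\ref{notloc}).

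Section~\ref{basic} contains two lemmas on martingales. The norm estimate is proved in Section~\ref{normsec} and the compactness criterion in Section~\ref{compsec}. Section~\ref{sharpsec} shows that the Dini condition is necessary. In Section~\ref{examples} we deduce the classical form of the $T(1)$ theorem and return to the Haar frame.

\section{Basic Properties of Random Dyadic Martingales}\label{basic}

Fix $N\in\Z\cup\{\infty\}$. Let $\sigma_i$, $i\le N$, be independent and uniformly distributed in $\{0,1\}^d$, and let $\sigma_i=0$ for $i>N$. We write $\EE$ for the expectation. The random grid $\DD=\bigcup_{j\in\Z}\DD_j$ is given by
$$\DD_j=\Big\{2^{-j}\big(z+[0,1)^d\big)+\sum_{i>j}2^{-i}\sigma_i:\ z\in\Z^d\Big\}.$$
If $N$ is finite, then $\DD_N$ consists of standard dyadic cubes. For $J\in\DD_j$, let $J^{(m)}$ be the cube of $\DD_{j-m}$ that contains $J$. The only probabilistic fact we need is immediate from the definition:
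\begin{itemize}
\item[(P)] Let $j\le N$. The generations $\DD_j,\DD_{j+1},\dots$ depend only on $(\sigma_i)_{i>j}$. Conditionally on these variables, a cube $J\in\DD_j$ is equally likely to occupy each of the $2^{md}$ positions in $J^{(m)}$.
\end{itemize}

Let $\av fJ$ be the $\mu$-average of $f$ over $J$, taken to be zero if $\mu(J)=0$. Put
$$E_jf=\sum_{J\in\DD_j}\av fJ1_J,\qquad\Delta_j=E_{j+1}-E_j,\qquad\Delta_Jf=1_J\Delta_jf\quad(J\in\DD_j).$$
The $\Delta_J$ are mutually orthogonal projections in $L^2(\mu)$. The range of $\Delta_J$ consists of mean zero functions in $\Ss$ that vanish outside $J$. The first lemma is the usual form of Carleson's embedding.

\begin{lm}\label{carleson}
Let $\alpha_J\ge0$ satisfy $\sum_{J\subset R}\alpha_J\le\Lambda\mu(R)$ for all $R\in\DD$. Then, for all numbers $t_J\ge0$,
$$\sum_{J\in\DD}\alpha_Jt_J^2\le\Lambda\int\sup_J\big(t_J^21_J\big)\,d\mu .$$
In particular, $\sum_J\alpha_J|\av fJ|^2\le4\Lambda\norm f^2$. If $u$ is a bounded function, the hypothesis holds for $\alpha_J=\norm{\Delta_Ju}^2$ with $\Lambda=\norm u_\infty^2$.
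\end{lm}

\begin{proof}
We may assume that only finitely many $t_J$ are nonzero. Apply the hypothesis to the maximal cubes with $t_J^2>t$, and integrate over $t>0$. This gives the first inequality, and the second follows from Doob's inequality. The last statement is Bessel's inequality for $u1_R$.
\end{proof}

The next lemma controls the oscillation of the martingale of $f$ over a block of generations.

\begin{lm}\label{window}
For $f\in L^2(\mu)$, $q\in\Z$ and $k\ge1$, let
$$H_{q,k}(x,y)=\max\big\{|E_lf(y)-E_{l'}f(x)|:\ q-4\le l,l'\le q+2k\big\}.$$
Then
$$\EE\sum_{q\le N}2^{qn}\iint_{|x-y|\le2^{2-q}}H_{q,k}(x,y)^2\,d\mu(x)\,d\mu(y)\lesssim k\norm f^2 .$$
\end{lm}

\begin{proof}
Put $M_q=\max_{q-4\le l\le q+2k}|E_lf-E_{q-4}f|$, so that
$$H_{q,k}(x,y)\le M_q(x)+M_q(y)+|E_{q-4}f(x)-E_{q-4}f(y)|.$$
By (M), the first two terms contribute at most a constant times $\sum_q\norm{M_q}^2$. By Doob's inequality and orthogonality,
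$$\sum_q\norm{M_q}^2\le4\sum_q\norm{(E_{q+2k}-E_{q-4})f}^2\le4(2k+4)\norm f^2 .$$

For the third term write $l=q-4$. If $|x-y|\le2^{2-q}=2^{-l}/4$, then the cubes of $\DD_l$ containing $x$ and $y$ coincide or touch. By (P), conditionally on $(\sigma_i)_{i>l}$, they have the same parent with probability at least $2^{-d}$. The function $E_lf$ depends only on $(\sigma_i)_{i>l}$. Therefore
\begin{align*}
\EE\iint_{|x-y|\le2^{2-q}}|E_lf(x)-E_lf(y)|^2\,d\mu\,d\mu
&\le2^d\,\EE\sum_{R\in\DD_{l-1}}\iint_{R\times R}|E_lf(x)-E_lf(y)|^2\,d\mu\,d\mu\\
&=2^{d+1}\,\EE\sum_{R\in\DD_{l-1}}\mu(R)\norm{\Delta_Rf}^2\lesssim2^{-qn}\,\EE\norm{\Delta_{l-1}f}^2 .
\end{align*}
Multiplying by $2^{qn}$ and summing over $q$ gives a contribution $\lesssim\norm f^2$.
\end{proof}

\section{Norm Estimates of Singular Integrals}\label{normsec}

In this section and the next, $\omega$ is a Dini modulus and $T$ is an $\omega$-singular integral with $V=V(T)<\infty$. We take $N=\infty$ only after $T$ is known to be bounded. For finite $N$, each pairing below takes only finitely many values as the grid varies, so all its expectations exist.

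Fix compactly supported $f,g\in L^2(\mu)$ and integers $a<b\le N$. For $e\in\{0,1\}$ let
$$\Gamma_e(T;f,g)=\sum_{j=a}^{b-1}\ip{TE_{j+e}f}{\Delta_jg}.$$
Telescoping gives
\begin{equation}\label{tele}
\ip{TE_bf}{E_bg}=\ip{TE_af}{E_ag}+\Gamma_0(T;f,g)+\Gamma_1(T^t;g,f).
\end{equation}
The hypotheses are symmetric in $T$ and $T^t$, so it is enough to estimate $\Gamma_e(T;f,g)$ for both values of $e$.

Fix an integer $r\ge1$, and put $s=2r+4$ and $J^*=J^{(s)}$. Call $J\in\DD$ \emph{good} if it lies in the cube concentric with $J^*$ of side $\ell(J^*)/2$. For a good cube,
\begin{equation}\label{good}
|x-y|\ge2^{2r+2}\ell(J)\qquad(x\in J,\ y\notin J^*).
\end{equation}
Let $\GG$ be the set of good cubes in the generations $a\le j<b$. For $J\in\DD_j$, the number $\ip{TE_{j+e}f}{\Delta_Jg}$ depends only on $(\sigma_i)_{i>j}$. By (P), conditionally on these variables, $J$ is good with probability $2^{-d}$. Hence
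$$\EE\,\Gamma_e(T;f,g)=2^d\,\EE\sum_{j=a}^{b-1}\ \sum_{J\in\GG\cap\DD_j}\ip{TE_{j+e}f}{\Delta_Jg}.$$
For $J\in\DD_j$ define
$$\varphi_J=T^t\Delta_Jg\in L^1(\mu)\cap L^2(\mu),\qquad F_J=E_{j+e}f-\av f{J^*}.$$
Then $\ip{TE_{j+e}f}{\Delta_Jg}=\int F_J\varphi_J\,d\mu+\av f{J^*}\int\varphi_J\,d\mu$. It follows that
\begin{equation}\label{split}
|\EE\,\Gamma_e(T;f,g)|\le2^d\,\EE\big(\Snear+\Spar+\Sfar\big),
\end{equation}
where
\begin{gather*}
\Snear=\sum_{J\in\GG}\Big|\int_{J^*}F_J\varphi_J\,d\mu\Big|,\qquad
\Spar=\sum_{J\in\GG}|\av f{J^*}|\,\Big|\int\varphi_J\,d\mu\Big|,\\
\Sfar=\sum_{J\in\GG}\int_{\R^d\setminus J^*}|F_J\varphi_J|\,d\mu .
\end{gather*}
We estimate these sums in turn. The first involves only the testing condition.

\begin{prop}\label{near}
For $I\in\DD$ let $c_I(f)=\mu(I)^{1/2}\big(\av fI-\av f{I^{(s+e)}}\big)$. Then
$$\Snear\lesssim2^{rd}\norm g\Big(\sum_{I\in\DD}v(I)^2|c_I(f)|^2\Big)^{1/2},\qquad\sum_{I\in\DD}|c_I(f)|^2\le(s+1)\norm f^2 .$$
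\end{prop}

\begin{proof}
Fix $R\in\DD$. For all $J$ with $J^*=R$, the function $1_RF_J$ is the same, namely
$$u_R=\sum_{I:\,I^{(s+e)}=R}c_I(f)\chi_I .$$
This sum has at most $2^{(s+1)d}$ terms, so
$$\norm{Tu_R}\lesssim2^{rd}\Big(\sum_{I:\,I^{(s+e)}=R}v(I)^2|c_I(f)|^2\Big)^{1/2}.$$
The cubes $J$ with $J^*=R$ are disjoint, and $\int_RF_J\varphi_J\,d\mu=\ip{Tu_R}{\Delta_Jg}$. Their total contribution to $\Snear$ is therefore at most $\norm{Tu_R}(\sum_{J^*=R}\norm{\Delta_Jg}^2)^{1/2}$. The Cauchy--Schwarz inequality in $R$ gives the first estimate. The second follows from the identity $\sum_I|c_I(f)|^2=\sum_j\norm{(E_j-E_{j-s-e})f}^2$.
\end{proof}

The second sum is a paraproduct. Put
$$\beta_J=\sup\Big\{\Big|\int T^th\,d\mu\Big|:\ h=\Delta_Jh,\ \norm h\le1\Big\},\qquad
\alpha_R=\sum_{J\text{ good},\ J^*=R}\beta_J^2 .$$

\begin{prop}\label{para}
We have $\Spar\le\norm g\big(\sum_R\alpha_R|\av fR|^2\big)^{1/2}$. For every $R_0\in\DD$,
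\begin{equation}\label{packing}
\sum_{R\subset R_0}\alpha_R\lesssim\big(v(R_0)^2+\delta(r)^2\big)\mu(R_0).
\end{equation}
\end{prop}

\begin{proof}
The first statement is the Cauchy--Schwarz inequality. For the second, consider the good cubes $J$ with $J^*\subset R_0$. Each of them lies in a maximal cube $W$ of this family, and the maximal cubes are disjoint. For $x\in W$ set
$$b_W(x)=\int_{\R^d\setminus R_0}\big(K(x,y)-K(x_W,y)\big)\,d\mu(y).$$
By \eqref{good}, (K2) and \eqref{tail}, we have $|b_W|\lesssim\delta(r)$ on $W$. If $J\subset W$ and $h=\Delta_Jh$, then $h$ has mean zero, and so
$$\int T^th\,d\mu=\ip{T1_{R_0}}h+\ip{b_W}h .$$
Thus $\beta_J\le\norm{\Delta_JT1_{R_0}}+\norm{\Delta_Jb_W}$. By Bessel's inequality, the left side of \eqref{packing} is at most $2\norm{T1_{R_0}}^2+2\sum_W\int_W|b_W|^2d\mu$, which gives the claim.
\end{proof}

The third sum involves only the kernel. This is the term for which a logarithmic factor was needed before.

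\begin{prop}\label{far}
We have $\EE\,\Sfar\lesssim\delta(r)\norm f\norm g$.
\end{prop}

\begin{proof}
For $Q\in\DD$ let $A(Q)=3Q^{(1)}\setminus3Q$. Then
\begin{equation}\label{annulus}
\ell(Q)\le|x-y|\le4\ell(Q)\qquad(x\in Q,\ y\in A(Q)).
\end{equation}
For each $J$, the sets $A(J^{(m)})$, $m\ge0$, partition the complement of $3J$. If $J$ is good, \eqref{good} and \eqref{annulus} show that only those with $m\ge2r$ can meet the complement of $J^*$. We divide these values of $m$ into the blocks $k\le m<2k$, where $k\in\{2r,4r,8r,\dots\}$. For $Q\in\DD_q$, let $\JJ(Q,k)$ be the set of cubes $J\subset Q$ whose generation $j$ satisfies $q+k\le j<q+2k$. Summing first over $Q=J^{(m)}$, we obtain
\begin{equation}\label{regroup}
\Sfar\le\sum_{k\in\{2r,4r,\dots\}}\ \sum_{q\le N}\ \sum_{Q\in\DD_q}\int_{A(Q)}\ \sum_{J\in\JJ(Q,k)}|F_J(y)|\,|\varphi_J(y)|\,d\mu(y).
\end{equation}

Fix $k$, a cube $Q\in\DD_q$ and a point $y\in A(Q)$. Let
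$$u_y=1_Q\,\big(K(\cdot,y)-E_{q+k}K(\cdot,y)\big).$$
By (K2) and \eqref{annulus}, the oscillation of $K(\cdot,y)$ on each cube of $\DD_{q+k}$ inside $Q$ is at most $\omega(2^{-k})2^{qn}$. Hence
\begin{equation}\label{sup}
\norm{u_y}_{L^\infty(\mu)}\le\omega(2^{-k})\,2^{qn}.
\end{equation}
Let $J\in\JJ(Q,k)$ have generation $j$. The function $E_{q+k}K(\cdot,y)$ is constant on $J$, and $\Delta_Jg$ has mean zero. So for $\mu$-almost every $y\in A(Q)$,
$$\varphi_J(y)=\int K(x,y)\Delta_Jg(x)\,d\mu(x)=\ip{\Delta_Ju_y}{\Delta_Jg}.$$
For $x\in J$ we have $F_J(y)=E_{j+e}f(y)-E_{j-s}f(x)$. Since $k\ge2r=s-4$, both $j+e$ and $j-s$ lie between $q-4$ and $q+2k$. In the notation of Lemma~\ref{window}, this means that
$$|F_J(y)|\le H_{q,k}(x,y)\qquad(x\in J).$$

Put $G(Q,k)^2=\sum_{J\in\JJ(Q,k)}\norm{\Delta_Jg}^2$. We apply the Cauchy--Schwarz inequality, and then Lemma~\ref{carleson} to the bounded function $u_y$, with $t_J=|F_J(y)|$ for $J\in\JJ(Q,k)$ and $t_J=0$ otherwise. By \eqref{sup},
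\begin{align*}
\sum_{J\in\JJ(Q,k)}|F_J(y)|\,|\varphi_J(y)|
&\le G(Q,k)\Big(\sum_{J\in\JJ(Q,k)}\norm{\Delta_Ju_y}^2|F_J(y)|^2\Big)^{1/2}\\
&\le\omega(2^{-k})\,2^{qn}\,G(Q,k)\Big(\int_QH_{q,k}(x,y)^2\,d\mu(x)\Big)^{1/2}.
\end{align*}
Now integrate over $y\in A(Q)$. Since $\mu(A(Q))\lesssim2^{-qn}$, the integral in \eqref{regroup} is at most a constant times
$$\omega(2^{-k})\,G(Q,k)\Big(2^{qn}\int_{A(Q)}\int_QH_{q,k}(x,y)^2\,d\mu(x)\,d\mu(y)\Big)^{1/2}.$$

Each $J$ belongs to $\JJ(Q,k)$ for exactly $k$ cubes $Q$, so $\sum_QG(Q,k)^2\le k\norm g^2$. By \eqref{annulus} and Lemma~\ref{window}, the expression in the last parentheses, summed over $q\le N$ and $Q\in\DD_q$, has expectation $\lesssim k\norm f^2$. The Cauchy--Schwarz inequality now gives
$$\EE\,\Sfar\lesssim\sum_{k\in\{2r,4r,\dots\}}k\,\omega(2^{-k})\norm f\norm g,$$
and \eqref{cond} completes the proof.
\end{proof}

We can now prove the $T(1)$ theorem for Dini kernels.

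\begin{thm}\label{main}
Let $\mu$ satisfy \textup{(M)}, let $\omega$ be a Dini modulus, and let $T$ be an $\omega$-singular integral. Then $T$ extends to a bounded operator on $L^2(\mu)$ if and only if $V(T)<\infty$. In that case, for every integer $r\ge1$,
$$\norm T\le C\Big(4^{rd}\,V(T)+\int_0^{2^{-r}}\omega(t)\,\frac{dt}t\Big),$$
where $C$ depends only on $d$ and $n$.
\end{thm}

\begin{proof}
Suppose that $V<\infty$. Let $\Ss_0$ be the span of the indicators of standard dyadic cubes, and let $f,g\in\Ss_0$. Choose a finite $N$ such that $f$ and $g$ are constant on the standard dyadic cubes of side $2^{-N}$, and take $b=N$. Then $E_bf=f$ and $E_bg=g$ for every grid. Choose $a<b$ so that $2^{-a}$ exceeds the diameter of the support of $f$. This support meets at most $2^d$ cubes of $\DD_a$, so
$$|\ip{TE_af}{E_ag}|\le2^{d/2}V\norm f\norm g.$$
Proposition~\ref{near} gives $\Snear\lesssim4^{rd}V\norm f\norm g$. Proposition~\ref{para} and Lemma~\ref{carleson} give $\Spar\lesssim(V+\delta(r))\norm f\norm g$. Taking expectations in \eqref{tele} and using \eqref{split} and Proposition~\ref{far}, we get
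$$|\ip{Tf}g|\lesssim\big(4^{rd}V+\delta(r)\big)\norm f\norm g .$$

Since $\Ss_0$ is dense in $L^2(\mu)$, the restriction of $T$ to $\Ss_0$ extends to a bounded operator $\widetilde T$ with the required norm. Its transpose agrees with $T^t$ on $\Ss_0$. For $f\in\Ss$ and $g\in\Ss_0$ we therefore have $\ip{Tf}g=\ip f{T^tg}=\ip{\widetilde Tf}g$. So $\widetilde T$ extends $T$. The converse is trivial.
\end{proof}

\begin{rem}
The constant in (K1) does not enter the estimate. If the generations in \eqref{regroup} are estimated one at a time, the same computation gives $\sum_m\sqrt m\,\omega(2^{-m})$, which corresponds to \eqref{logdini} with $\alpha=1/2$.
\end{rem}

\section{Compactness of Singular Integrals}\label{compsec}

The testing constants enter Propositions~\ref{near} and~\ref{para} cube by cube. We will show that the cubes on which $v$ is noticeably larger than $V_{ess}(T)$ contribute only a compact error.

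From now on $T$ is bounded and $N=\infty$. Fix $\tau>V_{ess}(T)$, and let $\XX$ be the set of cubes $Q\in\DD$ with $v(Q)>\tau$. Let $\alpha_R^t$ be the numbers $\alpha_R$ formed with $T^t$ in place of $T$. Let $E_{-\infty}$ be the strong limit of the decreasing projections $E_a$ as $a\to-\infty$. Define a seminorm, depending on the grid, by
$$\rho(f)^2=\norm{E_{-\infty}f}^2+\sum_{I\in\XX}\Big((\alpha_I+\alpha_I^t)|\av fI|^2+\sum_{e=0}^1\mu(I)\big|\av fI-\av f{I^{(s+e)}}\big|^2\Big).$$

\begin{lm}\label{remainder}
If $f_i\to0$ weakly in $L^2(\mu)$, then $\EE\,\rho(f_i)\to0$.
\end{lm}

\begin{proof}
By Propositions~\ref{near} and~\ref{para} and Lemma~\ref{carleson}, we have $\rho(f)\le C'\norm f$ with $C'$ independent of the grid. By dominated convergence, it suffices to prove that $\rho(f_i)\to0$ for each fixed grid. A bounded set meets at most $2^d$ cubes of $\DD_a$ when $-a$ is large, so $E_{-\infty}$ has rank at most $2^d$. The rest of $\rho(f)^2$ is a sum of squared moduli of linear functionals of $f$. We will show that the squared norms of these functionals are summable, which finishes the proof.

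There are a cube $B$ and a number $c>0$ such that
$$\mu(Q\cap B)\ge c\,\mu(Q)^{1/2}\qquad\text{whenever }v(Q)>\tau .$$
Otherwise we could find cubes $Q_i$ with $v(Q_i)>\tau$ and $\int_{[-i,i)^d}\chi_{Q_i}\,d\mu<1/i$. Then $\chi_{Q_i}\to0$ weakly, contrary to the choice of $\tau$. It follows that each $Q\in\XX$ satisfies
\begin{equation}\label{exc}
c^2\le\mu(Q\cap B)\le\mu(Q)\le\mu(B)^2/c^2 .
\end{equation}
By (M), the side lengths in $\XX$ are bounded below, so each cube of $\XX$ contains a minimal one. The minimal cubes are disjoint, and by \eqref{exc} there are finitely many of them. Hence $\XX$ is contained in finitely many chains $I_m=I_0^{(m)}$, $m\ge0$, with $I_0\in\XX$.

Consider one such chain and put $\mu_m=\mu(I_m)$. If $\mu_m\to\infty$, then by \eqref{exc} only finitely many $I_m$ belong to $\XX$. Suppose instead that the nondecreasing sequence $\mu_m$ is bounded. The functionals attached to $I_m$ have squared norms
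$$\frac{\alpha_{I_m}+\alpha^t_{I_m}}{\mu_m}\qquad\text{and}\qquad1-\frac{\mu_m}{\mu_{m+s+e}}\le\frac{\mu_{m+s+e}-\mu_m}{\mu_0}.$$
The first are summable over $m$ by \eqref{packing}, and the second by telescoping.
\end{proof}

\begin{thm}\label{compact}
Let $\mu$ satisfy \textup{(M)}, let $\omega$ be a Dini modulus, and let $T$ be an $\omega$-singular integral with $V(T)<\infty$. For every integer $r\ge1$,
$$\norm T_{ess}\le C\Big(4^{rd}\,V_{ess}(T)+\int_0^{2^{-r}}\omega(t)\,\frac{dt}t\Big),$$
where $C$ depends only on $d$ and $n$. In particular, $T$ is compact if and only if
$$\norm{T\chi_{Q_i}}+\norm{T^t\chi_{Q_i}}\to0$$
for every sequence of cubes such that $\chi_{Q_i}\to0$ weakly.
\end{thm}

\begin{proof}
Let $f$ and $g$ be compactly supported. Below, $C'$ denotes constants that may depend on $T$ and $r$, but not on $f$, $g$, $a$, $b$ or the grid. Separating the cubes of $\XX$ in Proposition~\ref{near} gives
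$$\Snear\lesssim4^{rd}\tau\norm f\norm g+C'\rho(f)\norm g .$$
Next, fix $R_0\in\DD$ and apply \eqref{packing} to the maximal dyadic subcubes of $R_0$ that are not in $\XX$. This yields
$$\sum_{R\subset R_0,\ R\notin\XX}\alpha_R\lesssim(\tau^2+\delta(r)^2)\mu(R_0).$$
By Proposition~\ref{para} and Lemma~\ref{carleson},
$$\Spar\lesssim(\tau+\delta(r))\norm f\norm g+\rho(f)\norm g .$$
The same estimates hold with $T^t$ in place of $T$ and with $f$ and $g$ interchanged.

Take expectations in \eqref{tele}, apply \eqref{split} and Proposition~\ref{far}, and let $b\to\infty$ and $a\to-\infty$. Since $T$ is bounded, the left side tends to $\ip{Tf}g$. The first term on the right tends to $\EE\ip{TE_{-\infty}f}{E_{-\infty}g}$, whose modulus is at most $\norm T\norm g\,\EE\rho(f)$. We obtain
$$|\ip{Tf}g|\le C\big(4^{rd}\tau+\delta(r)\big)\norm f\norm g+C'\big(\norm g\,\EE\rho(f)+\norm f\,\EE\rho(g)\big).$$
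By continuity this holds for all $f,g\in L^2(\mu)$.

If $\norm T_{ess}>0$, choose a weakly null sequence of unit vectors $f_i$ with $\norm{Tf_i}\to\norm T_{ess}$. The unit vectors $g_i=\overline{Tf_i}/\norm{Tf_i}$ are also weakly null, and $\ip{Tf_i}{g_i}=\norm{Tf_i}$. Lemma~\ref{remainder} now gives $\norm T_{ess}\le C(4^{rd}\tau+\delta(r))$. Letting $\tau$ decrease to $V_{ess}(T)$ proves the estimate.

If $V_{ess}(T)=0$, we let $r\to\infty$ and conclude that $T$ is compact. The converse follows from $V_{ess}(T)\le2\norm T_{ess}$.
\end{proof}

\section{Necessity of the Dini Condition}\label{sharpsec}

In the rest of the paper, $\mu$ is Lebesgue measure and $n=d$. Implied constants may now depend on $\omega$ and on fixed auxiliary functions. We use two elementary facts. First, monotonicity and subadditivity give
\begin{equation}\label{sub}
\omega(t_0)\min(1,t/t_0)\le2\omega(t)\qquad(t,t_0>0).
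\end{equation}
Second, by Baire's theorem, a lower semicontinuous seminorm $\ell^1\to[0,\infty]$ that is unbounded on the standard basis vectors must take the value $\infty$.

The following example is of a familiar kind, and we include it to complete the characterization.

\begin{thm}\label{sharp}
Suppose that the modulus $\omega$ is not a Dini modulus. Then there is an $\omega$-singular integral $T$ on $\R^d$, commuting with translations, such that $V(T)<\infty$ and $T$ is not bounded on $L^2(\R^d)$.
\end{thm}

\begin{proof}
Fix a smooth function $\eta$ supported in $\{1/2\le|x|\le2\}$ with $\int\eta=1$. For $L\ge1$, let $T_L$ be convolution with
$$\kappa_L(x)=e^{2\pi i2^Lx_1}\sum_{m=1}^L\omega(2^{-m})\,2^{(L-m)d}\,\eta(2^{L-m}x).$$
The $m$th summand of $\kappa_L$ lives where $|x|\approx2^{m-L}$. There its size is $\lesssim\omega(2^{-m})|x|^{-d}$ and its gradient is $\lesssim2^m\omega(2^{-m})|x|^{-d-1}$. If $|h|=t|x|$ with $t\le1/2$, only boundedly many summands are nonzero at $x$ or $x+h$. By \eqref{sub},
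$$|\kappa_L(x)|\lesssim|x|^{-d},\qquad|\kappa_L(x+h)-\kappa_L(x)|\lesssim\omega(t)|x|^{-d},$$
uniformly in $L$.

With $\xi^L=(2^L,0,\dots,0)$, the multiplier of $T_L$ is
$$\widehat\kappa_L(\xi)=\sum_{m=1}^L\omega(2^{-m})\,\widehat\eta\big(2^{m-L}(\xi-\xi^L)\big).$$
Hence $\norm{T_L}\ge\widehat\kappa_L(\xi^L)=\sum_{m\le L}\omega(2^{-m})\to\infty$. On the other hand, the bound $|\widehat\eta(\xi)|\lesssim\min(1,1/|\xi_1|)$ gives
$$|\widehat\kappa_L(\xi)|\lesssim1+\log^+\frac{2^L}{|\xi_1-2^L|}.$$
Let $Q$ be a cube of side $\ell$. Integrating $|\widehat{\chi_Q}|^2$ in $\xi_2,\dots,\xi_d$ leaves the probability density
$$w(\xi_1)=\frac{\sin^2(\pi\ell\xi_1)}{\pi^2\ell\,\xi_1^2}\le\frac1{\pi|\xi_1|}.$$
The multiplier is uniformly bounded where $|\xi_1-2^L|\ge2^{L-1}$. On the remaining interval we have $w\lesssim2^{-L}$, while the square of the logarithm has integral $\lesssim2^L$. So $\norm{T_L\chi_Q}\lesssim1$. The same holds for $T_L^t$, and thus $\sup_LV(T_L)<\infty$.

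For $c\in\ell^1$, the series $T_c=\sum_Lc_LT_L$ converges on $\Ss$. It defines a constant multiple of an $\omega$-singular integral, and $V(T_c)<\infty$. The seminorm $c\mapsto\norm{T_c}$ is lower semicontinuous and is unbounded on the basis vectors. Hence $\norm{T_c}=\infty$ for some $c$.
\end{proof}

\section{Examples and Some Applications}\label{examples}

\subsection{The David--Journ\'e theorem}
We now pass to the classical hypotheses. A \emph{bump} on a cube $Q$ is a smooth function $\theta$ supported in $Q$ with $|\partial^\gamma\theta|\lesssim\ell(Q)^{-|\gamma|}$ for all $\gamma$ up to some fixed order. A continuous linear map $T:C_c^\infty\to(C_c^\infty)'$ is \emph{weakly bounded} if $|\ip{T\theta_1}{\theta_2}|\lesssim|Q|$ for all pairs of bumps on a cube $Q$. If the kernel of $T$ is an $\omega$-kernel off the diagonal and $\omega$ is a Dini modulus, then $T1$ and $T^t1$ are defined as usual, as distributions modulo constants.

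\begin{cor}\label{dj}
Let $\omega$ be a Dini modulus, and let $T:C_c^\infty(\R^d)\to C_c^\infty(\R^d)'$ be a continuous linear map whose kernel is an $\omega$-kernel off the diagonal. Then $T$ is bounded on $L^2(\R^d)$ if and only if it is weakly bounded and $T1,T^t1\in BMO$.
\end{cor}

\begin{proof}
Necessity is classical. For sufficiency, let $P_\epsilon$ be convolution with $\eta_\epsilon=\epsilon^{-d}\eta(\cdot/\epsilon)$, where $\eta$ is smooth, even, supported in $[-1,1]^d$, and of integral one. Put $U=P_\epsilon TP_\epsilon$. All estimates below are uniform in $\epsilon$.

The kernel of $U$ is $K_\epsilon(x,y)=\ip{T\eta_\epsilon(\cdot-y)}{\eta_\epsilon(\cdot-x)}$. For $|x-y|\le20\epsilon$, weak boundedness gives $|K_\epsilon|\lesssim\epsilon^{-d}$ and $|\nabla K_\epsilon|\lesssim\epsilon^{-d-1}$. For $|x-y|\ge5\epsilon$, it is an average of translates of $K$. So $|K_\epsilon(x,y)|\lesssim(\epsilon+|x-y|)^{-d}$, and $U$ is a singular integral with the Dini modulus $C(\omega(t)+t)$. Moreover, $U1=P_\epsilon T1$ has $BMO$ norm $\lesssim1$. The operator $U$ is also weakly bounded: use the weak boundedness of $T$ when $\ell(Q)\ge\epsilon$, and the bound $|K_\epsilon|\lesssim\epsilon^{-d}$ otherwise.

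Fix a cube $Q$. The size estimate shows that $U1_Q$ on $\R^d\setminus Q$, and $U1_{3Q\setminus Q}$ on $Q$, have $L^2$ norm $\lesssim|Q|^{1/2}$. On $Q$ we have, modulo constants,
$$U1_Q=U1-U1_{3Q\setminus Q}-U1_{\R^d\setminus3Q},$$
and the last term has bounded oscillation by (K2). Hence there is a constant $c_Q$ with $\norm{U1_Q-c_Q}_{L^2(Q)}\lesssim|Q|^{1/2}$. Choose bumps $\theta_1,\theta_2$ on $Q$ such that $\theta_1$ is supported in $\frac12Q$, $\int\theta_1\approx|Q|$, and $\theta_2=1$ on $\frac34Q$. By weak boundedness and the size estimate,
$$|\ip{U1_Q}{\theta_1}|\le|\ip{U\theta_2}{\theta_1}|+|\ip{U(1_Q-\theta_2)}{\theta_1}|\lesssim|Q|.$$
Thus $|c_Q|\lesssim1$, and $\norm{U1_Q}\lesssim|Q|^{1/2}$. The same argument applies to $U^t$. Theorem~\ref{main} gives $\norm U\lesssim1$, and we finish by letting $\epsilon\to0$.
\end{proof}

Theorems that assume a Dini kernel and $L^2$ boundedness, such as the $A_2$ bound of~\cite{La}, therefore hold under the hypotheses of Corollary~\ref{dj}.

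\subsection{Wavelet analysis}
Let $d=1$, and recall the frame $\{\psi_{a,b}\}$ from Section~\ref{wl}. The next corollary gives testing criteria of the kind obtained in~\cite{BM} for weakly localized operators.

\begin{cor}\label{haar}
Let $\omega$ be a Dini modulus, let $T$ be an $\omega$-singular integral on $\R$, and put $h(a,b)=\norm{T\psi_{a,b}}+\norm{T^t\psi_{a,b}}$. Then $T$ is bounded if and only if $h$ is bounded. It is compact if and only if $h$ is bounded and vanishes at infinity on the affine group.
\end{cor}

\begin{proof}
Both conditions are necessary, because $\psi_{a,b}\to0$ weakly at infinity. Conversely, iterating the identity $\chi_{[b,b+a)}=2^{-1/2}(\psi_{2a,b}+\chi_{[b,b+2a)})$ gives
$$\chi_{[b,b+a)}=\sum_{m\ge1}2^{-m/2}\psi_{2^ma,b}\quad\text{in }L^2(\R).$$
Pairing with $T^tg$ and $Tg$ for $g\in\Ss$, we get
$$v\big([b,b+a)\big)\le\sum_{m\ge1}2^{-m/2}h(2^ma,b).$$
If $h$ is bounded, then $V(T)<\infty$ and Theorem~\ref{main} applies. If $\chi_{[b_i,b_i+a_i)}\to0$ weakly, then $(a_i,b_i)$ leaves every compact set, and so does $(2^ma_i,b_i)$ for each $m$. If $h$ also vanishes at infinity, dominated convergence gives $V_{ess}(T)=0$, and Theorem~\ref{compact} applies.
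\end{proof}

Finally, we show that Corollary~\ref{haar} does not follow from weak localization. Let $\mathcal N(T)\in[0,\infty]$ be the norm on $L^2(d\lambda)$ of the integral operator with kernel $|\ip{T\psi_{a,b}}{\psi_{a',b'}}|$. By Schur's test, $\mathcal N(T)<\infty$ whenever $T$ is $p$-weakly localized for some weight $p$.

\begin{prop}\label{notloc}
Let $\omega$ be a Dini modulus with $\sup_kk^{3/2}\omega(2^{-k})=\infty$. Then there is a bounded $\omega$-singular integral $T$ on $\R$ with $T1=T^t1=0$ and $\mathcal N(T)=\infty$. In particular, $T$ is not $p$-weakly localized for any $p$.
\end{prop}

\begin{proof}
Choose an even $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$ and $\widehat\phi=0$ at all nonzero integers. For instance, convolve $1_{[-1/2,1/2]}$ with a narrow bump. Let $P_t$ be convolution with $t^{-1}\phi(\cdot/t)$. Put $\omega_k=\omega(4^{-k})$ and
$$T_kf(x)=\omega_k\,e^{2\pi ix}\sum_{j=k+1}^{2k}\big(P_1f-P_{2^j}f\big)(x).$$
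Then $T_k1=T_k^t1=0$. Also $\norm{T_k}\lesssim k\omega_k\lesssim1$, by the Dini condition.

The kernel of $T_k$ is
$$k\omega_k\,e^{2\pi ix}\phi(x-y)-\omega_k\,e^{2\pi ix}g_k(x-y),\qquad g_k(u)=\sum_{j=k+1}^{2k}2^{-j}\phi(2^{-j}u).$$
The first term satisfies (K2) with a modulus $Ct$, and $t\lesssim\omega(t)$ for $t\le1$ by \eqref{sub}. The function $g_k$ is supported in $|u|\le4^k$, with $|g_k(u)|\lesssim|u|^{-1}$ and $|g_k'(u)|\lesssim|u|^{-2}$. So the second term satisfies (K2) with the modulus $C\omega_k\min(1,4^kt)$, which is again $\lesssim\omega(t)$ by \eqref{sub}. Both terms satisfy (K1) uniformly in $k$.

Let $A\ge8$ be a large constant, and let $A\le a\le2^k/A$. On the interval $[b+a/8,\,b+3a/8]$ we have $P_1\psi_{a,b}=a^{-1/2}$, while $|P_{2^j}\psi_{a,b}|\lesssim a^{1/2}2^{-j}\le a^{-1/2}/A$ for $j>k$. On this interval, therefore,
$$T_k\psi_{a,b}(x)=k\omega_k\,a^{-1/2}\big(e^{2\pi ix}+O(1/A)\big).$$
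The function $|\widehat\psi(\xi)|=2\sin^2(\pi\xi/2)/(\pi\xi)$ is bounded below on $[1/2,1]$. If $A$ is fixed large enough, it follows that
$$|\ip{T_k\psi_{a,b}}{\psi_{a',b'}}|\gtrsim k\omega_k\,a^{-1/2}\qquad\text{for }\tfrac12\le a'\le1,\quad\tfrac a8\le b'-b\le\tfrac a4 .$$

Let $F(a,b)=a^{1/2}$ on $\{A\le a\le2^k/A,\ |b|\le2^{k+1}\}$ and $G=1$ on $\{1/2\le a'\le1,\ |b'|\le2^k\}$, both vanishing elsewhere. For large $k$, their squared norms in $L^2(d\lambda)$ are comparable to $k2^k$ and $2^k$. The lower bound above gives
$$\iint|\ip{T_k\psi_{a,b}}{\psi_{a',b'}}|\,F(a,b)\,G(a',b')\,d\lambda\,d\lambda\gtrsim k^2\omega_k2^k .$$
Thus $\mathcal N(T_k)\gtrsim k^{3/2}\omega_k$, which is unbounded in $k$.

For $c\in\ell^1$, the operator $T_c=\sum_kc_kT_k$ is a constant multiple of a bounded $\omega$-singular integral, and $T_c1=T_c^t1=0$. By Fatou's lemma, the seminorm $c\mapsto\mathcal N(T_c)$ is lower semicontinuous. As in Section~\ref{sharpsec}, it must be infinite for some $c$.
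\end{proof}

\end{document}
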